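\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sfm}{\mathsf{m}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\avg}[1]{\big\langle #1\big\rangle}

\begin{document}

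\title[Nonuniqueness for the Einstein vacuum equations]{Null rotations and the nonuniqueness of weak solutions to the Einstein vacuum equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in dimension at least four, every Lorentzian metric is a uniform limit of weak solutions to the Einstein vacuum equations which are continuous and have locally square-integrable Christoffel symbols. This is the class in which Christodoulou formulated strong cosmic censorship. As an application, every smooth vacuum initial data set has uncountably many nonisometric globally hyperbolic developments in this class, and no spacetime contains them all. In particular, there are nonflat weak solutions that coincide with the Minkowski metric outside an arbitrarily small ball.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Uniqueness at low regularity}
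By Choquet-Bruhat \cite{CB52} and Choquet-Bruhat--Geroch \cite{CBG}, smooth vacuum initial data have a maximal globally hyperbolic development, into which every smooth globally hyperbolic development embeds. Chru\'sciel \cite{Chr} extended this to data of class $H^s\times H^{s-1}$ in $d$ space dimensions, where $s>d/2+1$ is an integer; see also Parlongue \cite{Par}. These proofs compare two solutions in wave coordinates, which are not available for rough metrics. Braun \cite{Braun} recently introduced an elliptic substitute, the $p$-harmonic gauge, which exists for every H\"older continuous Lorentzian metric. He used it to prove that isometries between such metrics gain one derivative, and announced applications to the Einstein equations. Behind these works lies the question whether a rough solution of the Einstein equations is still determined by its initial data.

There is a natural class in which to ask it. Geroch--Traschen \cite{GT} observed that curvature is a well-defined distribution once the metric and its inverse are locally bounded and the Christoffel symbols belong to $L^2_\loc$; see also LeFloch--Mardare \cite{LM}. Christodoulou \cite{Chd} formulated strong cosmic censorship as generic inextendibility by metrics of class $C^0\cap H^1_\loc$, the point being to exclude continuations as weak solutions. For recent inextendibility results at this regularity, see Cameron--Sbierski \cite{CS} and \cite{OAI}. Nonsmooth solutions have been constructed under torus symmetry by LeFloch--Smulevici \cite{LS} and Le Floch--LeFloch \cite{LL}, and for impulsive waves by Luk--Rodnianski \cite{LR}.

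In this paper, we show that uniqueness fails in Christodoulou's class for every smooth initial data set, and that it fails within the globally hyperbolic region.

Throughout, manifolds are smooth, second countable, and of dimension $1+d$, where $d\geq 3$. The signature is $-,+,\dots,+$. A \textbf{weak solution} is a Lorentzian metric of class $C^0\cap H^1_\loc$ whose distributional Ricci tensor vanishes, cf.~Definition~\ref{def:weak}. Norms of tensors on a manifold refer to a fixed Riemannian metric.

\subsection{Flexibility of weak solutions}
Our first result is an $h$-principle for the Einstein vacuum equations.

\begin{theorem}[Density of weak solutions]\label{thm:dense}
Let $g_0$ be a smooth Lorentzian metric on $M$ and let $\varepsilon\colon M\to(0,\infty)$ be continuous. Then there is a weak solution $g$ on $M$ with $|g-g_0|\leq\varepsilon$ everywhere and $g=g_0$ at every point where $\Ric(g_0)$ vanishes.
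\end{theorem}

In particular, weak solutions are dense among all continuous Lorentzian metrics in the fine $C^0$-topology. The theorem follows from a quantitative local statement.

\begin{proposition}[Correction of approximate solutions]\label{prop:local}
For every compact set $\calK_0$ of Lorentzian matrices, there is $C\geq 1$ with the following property. Let $\Omega\subset\R^{1+d}$ be open and bounded, let $g_0$ be smooth near $\overline\Omega$ with values in $\calK_0$, and let $\varepsilon\in(0,1/C]$. Then there are Lorentzian metrics $g_k\in g_0+C^\infty_{\mathrm c}(\Omega)$ which converge uniformly and in $H^1(\Omega)$ to a Lorentzian metric $g$, such that $\Ric(g_k)\to0$ in $L^1(\Omega)$ and
\begin{align*}
\|g-g_0\|_{C^0(\Omega)}\leq\varepsilon,\qquad \|\partial(g-g_0)\|_{L^2(\Omega)}^2\leq\varepsilon^{-C}\,\|\Ric(g_0)\|_{L^1(\Omega)}.
\end{align*}
\end{proposition}

\subsection{Nonuniqueness in the Cauchy problem}
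We use a weak notion of isometric embedding, which only asks that the time separation be locally preserved, cf.~Definition~\ref{def:emb}. Thus, the solutions in our second result are not related by rough changes of coordinates.

\begin{theorem}[Nonuniqueness]\label{thm:nonuniq}
Let $(M,\bar g)$ be a smooth globally hyperbolic vacuum spacetime with a smooth spacelike Cauchy hypersurface $\Sigma$. Let $B\subset I^+(\Sigma)$ be nonempty and open and let $\varepsilon>0$. Then there is a family $(g_\sfm)_{\sfm>0}$ of weak solutions on $M$ with the following properties.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $g_\sfm=\bar g$ outside a compact subset of $B$, and $\|g_\sfm-\bar g\|_{C^0}+\|g_\sfm-\bar g\|_{H^1}\leq\varepsilon$.
\item $g_\sfm$ has a smooth Cauchy temporal function with level set $\Sigma$.
\item On some nonempty open subset of $B$, $g_\sfm$ is smooth and isometric to a part of the Schwarzschild spacetime of mass $\sfm$.
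\item Into any given strongly causal spacetime with continuous metric, at most countably many of the spacetimes $(M,g_\sfm)$ embed isometrically.
\end{enumerate}
\end{theorem}

All these metrics equal $\bar g$ near $\Sigma$, so they attain the same initial data in the classical sense. By (iv), they form uncountably many isometry classes, and the theorem of Choquet-Bruhat--Geroch has no analog for weak solutions. If $\bar g$ is the Minkowski metric, curvature appears out of flat space and disappears again without trace. This is the gravitational counterpart of the compactly supported Euler flows of Scheffer \cite{Sch} and Shnirelman \cite{Shn}. We are not aware of a previous example of two globally hyperbolic weak solutions with the same smooth data and different local geometry.

On closed manifolds, the initial data say nothing about later data.

\begin{corollary}[Prescribed initial and final data]\label{cor:connect}
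Let $(\gamma_0,k_0)$ and $(\gamma_1,k_1)$ be smooth solutions of the vacuum constraint equations on a closed $d$-manifold $\Sigma$. Then there are an open interval $I\supset[0,1]$ and a weak solution on $I\times\Sigma$ for which every slice $\{t\}\times\Sigma$ is a Cauchy hypersurface, and which for $i\in\{0,1\}$ is smooth near $\{i\}\times\Sigma$ and induces $(\gamma_i,k_i)$ there.
\end{corollary}

\subsection{Almost isometries}
We describe the idea of the proof. Braun \cite{Braun} points out, using an example of Calabi--Hartman \cite{CH}, that his regularity theorem fails for continuous metrics. The reason is that the differential of an almost isometry can drift through the isometry group over many scales; compare John \cite{John}. The Lorentz group is not compact, so such a drift can change the \emph{size} of a tensor while hardly changing the metric. We use it to shrink the Ricci tensor.

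For the metric $-2\,\rmd u\,\rmd v+\rmd x^2+\rmd y^2$, the null rotation with parameter $\sigma$ fixes $\rmd u$ and sends $\rmd x$ to $\rmd x+\sigma\,\rmd u$. Given a large number $s$ and $|\sigma|\leq 2s$, it acts by
\begin{align}\label{eq:idea}
\rmd u^2-s^{-2}\,\rmd x^2\;\longmapsto\;(1-\sigma^2/s^2)\,\rmd u^2+O(1/s).
\end{align}
The tensor on the left is a small perturbation of null dust. Its image is small if $\sigma=\pm s$. Accordingly, we concentrate a null component of the Ricci tensor on thin tubes, and then, after adding the small transverse stress in \eqref{eq:idea}, on still thinner sheets of codimension two. We pull back by a compactly supported almost isometry whose differential on most of each sheet is close to a null rotation with parameter $\pm s$. In codimension two, the cost in $H^1$ is only polynomial in $s$. Scalar curvature, which diffeomorphisms cannot shrink, is removed by waves with nonnull phase. Iterating gives Proposition~\ref{prop:local}.

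Several ingredients have well-known ancestors. The iteration is in the spirit of Nash \cite{Nash} and De Lellis--Sz\'ekelyhidi \cite{DLS}, and concentrated building blocks were used by Buckmaster--Vicol \cite{BV} and Modena--Sz\'ekelyhidi \cite{MS}. Lohkamp \cite{Loh} proved $C^0$-density theorems for Riemannian curvature inequalities. Our tubes are a linear version of the vacuoles of Einstein--Straus \cite{ES}, and the use of the self-interaction of high-frequency waves goes back to Choquet-Bruhat \cite{CB69}. The freedom to slide along the generators of a null hypersurface is familiar from the theory of null shells \cite{BI}. The stopping time in Lemma~\ref{lem:mart} follows a classical way to construct Zygmund functions, cf.~Kahane \cite{Kah}. What we believe to be new is the cancellation \eqref{eq:idea} and its realization within $C^0\cap H^1$.

\subsection{Remarks}
\begin{enumerate}[label=\arabic*.]
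\item Strong cosmic censorship, as a statement on the inextendibility of smooth developments, is not contradicted by our results. They show that determinism in Christodoulou's class requires an admissibility condition in addition to the field equations and global hyperbolicity.
\item Under suitable uniform bounds, the Einstein tensor of a high-frequency limit of smooth vacuum metrics is trace-free and obeys the weak energy condition; see Burnett \cite{Bur}, Green--Wald \cite{GW}, and the survey of Huneau--Luk \cite{HL}. By Theorem~\ref{thm:dense}, uniform limits of weak solutions obey no restriction at all.
\item We obtain no modulus of continuity, and we make no claim about H\"older metrics. We also make no claim for $d=2$.
\end{enumerate}

\section{Weak solutions and curvature expansions}\label{sec:prelim}

In coordinates, $|\cdot|$ is the Euclidean norm of the components of a tensor and $\partial$ denotes coordinate derivatives. Products of covectors are symmetric products. The letters $c$ and $C$ denote positive constants that may change from line to line. Unless stated otherwise, they depend only on $d$.

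\begin{definition}[Weak solution]\label{def:weak}
A continuous Lorentzian metric $g$ of class $H^1_\loc$ is a \textbf{weak solution} if in every smooth chart,
\begin{align}\label{eq:ric}
\Ric(g)_{\mu\nu}:=\partial_\alpha\Gamma^\alpha_{\mu\nu}-\partial_\nu\Gamma^\alpha_{\alpha\mu}+\Gamma^\alpha_{\alpha\beta}\Gamma^\beta_{\mu\nu}-\Gamma^\alpha_{\mu\beta}\Gamma^\beta_{\nu\alpha}
\end{align}
vanishes as a distribution.
\end{definition}

\begin{lemma}[Closedness]\label{lem:closed}
Let smooth Lorentzian metrics $g_k$ converge locally uniformly and in $H^1_\loc$ to a Lorentzian metric $g$. If $\Ric(g_k)\to0$ in $L^1_\loc$, then $g$ is a weak solution.
\end{lemma}

\begin{proof}
The Christoffel symbols converge in $L^2_\loc$ and their products converge in $L^1_\loc$. Hence \eqref{eq:ric} passes to the limit.
\end{proof}

Let $\calF$ stand for the Ricci tensor or the scalar curvature. In both cases,
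\begin{align}\label{eq:struct}
\calF(g)=\calA(g)\,\partial^2g+\calB(g)(\partial g,\partial g),
\end{align}
where the coefficients $\calA$ and $\calB$ are smooth functions of the matrix $g$. For $\calF=\Scal$, the first term is $(g^{\alpha\mu}g^{\beta\nu}-g^{\alpha\beta}g^{\mu\nu})\,\partial_\alpha\partial_\beta g_{\mu\nu}$.

Fix a constant Lorentzian metric $\eta$ with wave operator $\Box$. Let $\calF'(h):=\calA(\eta)\,\partial^2h$ be the linearization of $\calF$ at $\eta$. For a constant symmetric tensor $S$, set
\begin{align*}
\check S:=S-\frac{\tr_\eta S}{d-1}\,\eta.
\end{align*}

\begin{lemma}[Curvature expansions]\label{lem:exp}
If $|g-\eta|$ and $|h|$ are sufficiently small, then
\begin{align}
|\calF(\eta+h)-\calF'(h)|&\leq C\big[|h|\,|\partial^2h|+|\partial h|^2\big],\label{eq:quad}\\
|\calF(g+h)-\calF(g)-\calF(\eta+h)|&\leq C\,|g-\eta|\big[|\partial^2h|+|\partial h|^2\big]\nonumber\\
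&\quad+C\,|h|\big[|\partial^2g|+|\partial g|^2\big]+C\,|\partial g|\,|\partial h|.\label{eq:super}
\end{align}
The smallness threshold and $C$ are uniform when $\eta$ ranges over a compact set. Moreover, for every smooth function $\phi$,
\begin{align}\label{eq:lin}
\Ric'(\phi\,\check S)_{\mu\nu}=-\tfrac12\,\Box\phi\;\check S_{\mu\nu}+\tfrac12\big[S_\mu{}^\alpha\,\partial_\alpha\partial_\nu\phi+S_\nu{}^\alpha\,\partial_\alpha\partial_\mu\phi\big].
\end{align}
\end{lemma}

\begin{proof}
The two estimates follow from \eqref{eq:struct} and the local Lipschitz continuity of $\calA$ and $\calB$. With $\tilde h:=h-\frac12(\tr_\eta h)\,\eta$, the linearized Ricci tensor is given by
\begin{align*}
2\Ric'(h)_{\mu\nu}=-\Box h_{\mu\nu}+\partial_\mu\partial^\alpha\tilde h_{\alpha\nu}+\partial_\nu\partial^\alpha\tilde h_{\alpha\mu}.
\end{align*}
For $h=\phi\,\check S$ we have $\tilde h=\phi\,S$, which gives \eqref{eq:lin}.
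\end{proof}

\section{Some auxiliary functions}\label{sec:aux}

\subsection{Tubes}\label{sub:tubes}
Let $(v,\xi)\in\R\times\R^d$ be linear coordinates. Given $R\geq10$ and $\ell\geq1$, define the cylinder $Z$ and its core $Z'$ by
\begin{align*}
Z:=\{|v|\leq\ell R,\ |\xi|\leq R\},\qquad Z':=\{|v|\leq\ell R,\ |\xi|\leq3\}.
\end{align*}
We write $\avg{\cdot}$ for the mean over $Z$. Note that $\avg{1_{Z'}}=3^dR^{-d}$.

Fix nonzero smooth functions $\rho_0$ on $\R^d$ and $\chi_0$ on $\R$ with values in $[0,1]$, where $\rho_0$ is radial and supported in $\{|\xi|<1\}$ and $\chi_0$ is supported in $(-1/2,1/2)$. Set
\begin{align*}
\rho:=\rho_0(\xi)^2,\qquad\chi:=\chi_0\Big(\frac{v}{\ell R}\Big)^2,\qquad\omega:=\chi\,\rho(\xi/R).
\end{align*}
Then $0\leq\omega\leq1$, and $\avg{\omega}$ is a positive constant independent of $R$ and $\ell$.

Let $\phi$ be the decaying solution of $\Delta\phi=\rho$ on $\R^d$. Outside a ball of radius less than one, it is a multiple of $|\xi|^{2-d}$. Therefore $\phi_R:=\phi-R^{2-d}\phi(\cdot/R)$ is compactly supported in $\{|\xi|<R\}$, and
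\begin{align}\label{eq:tube1}
\chi\,\Delta\phi_R=\chi\rho-R^{-d}\omega.
\end{align}
With $\nabla$ denoting derivatives in $(v,\xi)$, we have for $j\in\{0,1,2\}$
\begin{align}\label{eq:tube2}
|\nabla^j(\chi\phi_R)|\leq C\,(1+|\xi|)^{2-d-j},\qquad\avg{|\chi'|\,|\nabla\phi_R|+|\chi''|\,|\phi_R|}\leq C\,\ell^{-1}R^{-d}.
\end{align}
We will repeatedly use that $\avg{(1+|\xi|)^{2-2d}}\leq CR^{-d}$, which holds as $d\geq3$.

\subsection{Sheets}
Let $s\geq2$ and set $\beta:=s^{-4}$ and $N:=\lceil s^{11}\rceil$. We first construct a function whose slope is close to $\pm s$ on most of the line, although each scale contributes only $O(\beta)$ to it.

\begin{lemma}[Stopping time construction]\label{lem:mart}
There are an absolute integer $K\geq4$ and smooth $1$-periodic functions $f_1,\dots,f_N$ on $\R$ such that, with $\sigma_k:=f_1'+\dots+f_k'$,
\begin{align*}
|f_k^{(j)}|\leq C\beta K^{k(j-1)}\quad(0\leq j\leq3),\qquad|\sigma_k|\leq s+C\beta,\qquad\int_0^1\Big|1-\frac{\sigma_N^2}{s^2}\Big|\,\rmd x\leq\frac Cs.
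\end{align*}
\end{lemma}

\begin{proof}
Fix $\varphi\in C^\infty_{\mathrm c}(0,1)$ with $\int(\varphi')^2=2$, and set $\sigma_0:=0$. We proceed by induction on $k$. Call an interval $I=[iK^{-k},(i+1)K^{-k}]$ of generation $k$ \emph{active} if $|\sigma_{k-1}|\leq s$ on $I$ and, in case $k\geq2$, the interval of generation $k-1$ containing it is active. Set $f_k(x):=\beta K^{-k}\varphi(K^kx-i)$ on active intervals and $f_k:=0$ on the others. The first two bounds follow, with $C$ independent of $K$. Also, $|\sigma_{k-1}'|\leq C\beta K^{k-1}$.

If $I$ is active, integration by parts gives
\begin{align*}
\int_I\big[\sigma_k^2-\sigma_{k-1}^2\big]=\int_I(f_k')^2-2\int_I\sigma_{k-1}'\,f_k\geq\Big[2-\frac CK\Big]\beta^2|I|\geq\beta^2|I|,
\end{align*}
once $K$ is fixed large enough. Let $A$ be the union of the active intervals of generation $N$ in $[0,1]$. It lies in the union of the active intervals of each earlier generation. Hence $N\beta^2|A|\leq\int_0^1\sigma_N^2\leq Cs^2$, that is, $|A|\leq C/s$.

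A point of $[0,1]\setminus A$ lies in an inactive interval $I$ of some smallest generation $k$. On $I$ we have $\sigma_N=\sigma_{k-1}$. This function exceeds $s$ in modulus somewhere on $I$ and has oscillation at most $C\beta$ on $I$. Thus $\big||\sigma_N|-s\big|\leq C\beta$ on $[0,1]\setminus A$, and the last bound follows.
\end{proof}

For $(y,z)\in\R^2$, let $r$ be the distance to $\Z^2$ and let $\varrho:=\min\{1/r,K^N\}$. Then $\varrho\geq\sqrt2$, $r\varrho\leq1$, and
\begin{align}\label{eq:varrho}
\int_{[0,1]^2}\big[\varrho+\log^2\varrho\big]\leq C,\qquad\int_{[0,1]^2}\varrho^2\leq CN.
\end{align}

\begin{lemma}[Extension off the sheets]\label{lem:F}
There is a smooth $\Z^3$-periodic function $F(x,y,z)$ which vanishes for $r\geq1/4$, satisfies $F_x=\sigma_N(x)$ for $r\leq K^{-N}/2$, and obeys
\begin{align*}
|F|+|F_y|+|F_z|\leq C\beta,\qquad|F_x|\leq C\min\{s,\log\varrho\},\qquad|\nabla^jF|\leq C\beta\varrho^{j-1}\quad(j=2,3).
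\end{align*}
\end{lemma}

\begin{proof}
Let $\vartheta\colon[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Set $F:=\sum_{k=1}^N\vartheta(K^kr)\,f_k(x)$. The derivatives of order $j\leq3$ of the $k$-th term are bounded by $C\beta K^{k(j-1)}$, and this term vanishes unless $K^k\leq\varrho$. This gives the bounds on $F$, $\nabla^2F$, and $\nabla^3F$, as well as $|F_x|\leq C\log\varrho$.

At each point, at most one index $k$ satisfies $K^kr\in(1/2,1)$. The cutoffs with $K^kr\leq1/2$ equal $1$ and those with $K^kr\geq1$ vanish. Hence at most one term contributes to $F_y$ and $F_z$, and $F_x$ differs from one of $\sigma_0,\dots,\sigma_N$ by at most $C\beta$.
\end{proof}

Finally, let $G$ be a Green function of $\R^2/\Z^2$, so that $\Delta G=\delta_0-1$ and $G-(2\pi)^{-1}\log r$ is smooth near $0$. Let $\mu\geq0$ be a standard mollifier on this torus, of integral one and supported in $\{r\leq K^{-N}/2\}$. Then $\psi:=G*\mu$ is smooth and
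\begin{align}\label{eq:psi}
\Delta\psi=\mu-1,\qquad|\psi|\leq C\log\varrho,\qquad|\nabla^j\psi|\leq C\varrho^j\quad(j=1,2).
\end{align}

\section{Building blocks}\label{sec:blocks}

We construct two compactly supported perturbations of a flat metric on the cylinder $Z$. The first creates a multiple of the square of an almost null covector as Ricci curvature. The second creates scalar curvature. In both, $\varsigma\in\{-1,1\}$ is a prescribed sign, $\epsilon>0$ is an amplitude, and
\begin{align*}
\tau:=\epsilon\,R^{-d}.
\end{align*}

\subsection{The null block}
Consider coordinates $(u,v,x,y)$, where $x\in\R^{d-2}$, and the constant metric
\begin{align}\label{eq:eta}
\eta:=-2\,\rmd u\,\rmd v-s^{-6}\,\rmd v^2+|\rmd x|^2+\rmd y^2.
\end{align}
It stays in a compact set of Lorentzian matrices as $s\to\infty$. Norms and the symbol $\partial$ refer to these coordinates. We set $z:=s^3u$ and $\xi:=(x,y,z)$, and use the notation of \S\ref{sub:tubes} for $(v,\xi)$. Since $\eta^{uu}=s^{-6}$, the operator $\Box$ acts on functions of $\xi$ as the Euclidean Laplacian.

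\begin{proposition}[Null block]\label{prop:null}
For every $s\geq C$, there are $\epsilon\in[s^{-C},1]$, $\ell\geq1$, and $C_s>0$ such that the following holds for both signs $\varsigma$ and all sufficiently large $R$. There are a smooth symmetric tensor $h$ supported in the interior of $Z$, and a smooth diffeomorphism $\Phi$ of $\R^{1+d}$ equal to the identity outside a compact subset of the interior of $Z'$, such that
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $|h|+|\Phi^*(\eta+h)-\eta|\leq C/s$, $|\rmd\Phi|\leq Cs^2$, and $1/2\leq|\det\rmd\Phi|\leq2$,
\item $|\partial^jh|\leq C_s\,(1+|\xi|)^{2-d-j}$ for $j\in\{0,1,2\}$,
\item $\avg{|\partial h|^2+|\partial^2\Phi|^2}\leq s^C\tau$, and
\item $\avg{|\Phi^*\Ric(\eta+h)+\varsigma\tau\omega\,\rmd u^2|}+\avg{|\Scal(\eta+h)\circ\Phi|}\leq C\tau/s$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work with parameters $\epsilon\in(0,1]$, $\lambda\geq s$, and $\ell\geq1$, which are fixed in Step 5. The letter $P$ denotes a power of $s$ whose exponent depends only on $d$. In particular, $P$ is independent of $\epsilon$, $\lambda$, $\ell$, and $R$, and $N\leq P$.

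The functions $r$, $\varrho$, $\mu$, and $\psi$ are evaluated at $(\lambda y,\lambda z)$. The function $F$ and its derivatives are evaluated at $(\lambda x^1,\lambda y,\lambda z)$. Since $\lambda\geq1$, every nonnegative $\Z^3$-periodic function $q$ satisfies
\begin{align}\label{eq:periodic}
\avg{1_{Z'}\,q(\lambda x^1,\lambda y,\lambda z)}\leq C\,R^{-d}\int_{[0,1]^3}q.
\end{align}

\emph{Step 1. The diffeomorphism.} Let $\zeta$ be a cutoff function which equals $1$ on $\{|v|\leq\ell R/2+1,\ |\xi|\leq2\}$, is supported in the interior of $Z'$, and whose first two derivatives in $(v,\xi)$ are bounded by $C$. Set
\begin{align*}
f:=\lambda^{-1}\zeta F,\qquad\sigma:=\zeta F_x,\qquad w:=s^{-3}\lambda^{-1}\big(\lambda z-[\lambda z]\big),
\end{align*}
where $[\cdot]$ is the nearest integer. Near the support of $\sigma$, the function $w$ is smooth, with $\rmd w=\rmd u$ and $|w|\leq s^{-3}\lambda^{-1}r$. Let $\Phi$ change only the coordinates $v$ and $x^1$, according to
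\begin{align*}
v\longmapsto v+f+\tfrac12\,w\sigma^2,\qquad x^1\longmapsto x^1+w\sigma.
\end{align*}
By Lemma~\ref{lem:F}, $|\sigma|\leq Cs$, and $\Phi$ moves points by at most $C/\lambda\leq1$. Consider the one-forms
\begin{align*}
\alpha_1&:=\rmd f-\sigma\,\rmd x^1=\lambda^{-1}F\,\rmd\zeta+\zeta\,\big[F_y\,\rmd y+s^3F_z\,\rmd u\big],\\
\alpha_2&:=w\,\rmd\sigma.
\end{align*}
The same lemma and $r\varrho\leq1$ give
\begin{align*}
|\alpha_1|\leq Cs^3\beta=\frac Cs,\qquad|\alpha_2|\leq C\,r\big[\lambda^{-1}\log\varrho+\beta\varrho\big]\leq\frac Cs.
\end{align*}
We have
\begin{align}\label{eq:pull}
\begin{split}
\Phi^*\rmd x^1&=\rmd x^1+\sigma\,\rmd u+\alpha_2,\\
\Phi^*\rmd v&=\rmd v+\sigma\,\rmd x^1+\tfrac12\,\sigma^2\,\rmd u+\alpha_1+\sigma\alpha_2,
\end{split}
\end{align}
so $|\rmd\Phi|\leq Cs^2$. When we insert \eqref{eq:pull} into \eqref{eq:eta}, the large terms cancel:
\begin{align}\label{eq:strain}
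\Phi^*\eta-\eta=-2\,\rmd u\,\alpha_1+2\,\rmd x^1\alpha_2+\alpha_2^2-s^{-6}\big[(\Phi^*\rmd v)^2-\rmd v^2\big]=O(1/s).
\end{align}
Taking determinants, $1/2\leq|\det\rmd\Phi|\leq2$ for $s\geq C$. Thus $\Phi$ is a proper local diffeomorphism of $\R^{1+d}$, hence a covering map, hence a diffeomorphism. It maps $Z'$ and $Z$ onto themselves. Consequently, pulling back a covariant two-tensor increases the mean of its norm by at most a factor $Cs^4$.

Differentiating once more and using Lemma~\ref{lem:F}, $|w|\leq\lambda^{-1}r$, and $r\varrho\leq1$, we find $|\partial^2\Phi|\leq P\lambda\varrho\,1_{Z'}$. By \eqref{eq:varrho} and \eqref{eq:periodic},
\begin{align}\label{eq:PhiH2}
\avg{|\partial^2\Phi|^2}\leq P\lambda^2R^{-d}.
\end{align}

\emph{Step 2. The perturbation.} Let $\theta:=\rmd u+s^{-6}\,\rmd v$, the covector dual to $-\partial_v$. Define
\begin{align*}
S_1:=\theta^2,\qquad S_2:=\theta^2-s^{-2}(\rmd x^1)^2,
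\end{align*}
and $h:=h_1+h_2$, where
\begin{align*}
h_1:=-2\varsigma\epsilon\,\chi\,\phi_R\,\check S_1,\qquad h_2:=-2\varsigma\epsilon\,\lambda^{-2}\chi\,\rho\,\psi\,\check S_2.
\end{align*}
By \eqref{eq:tube2} and \eqref{eq:psi}, for $j\in\{0,1,2\}$,
\begin{align}\label{eq:hbounds}
|\partial^jh_1|\leq P\epsilon\,(1+|\xi|)^{2-d-j},\qquad|\partial^jh_2|\leq P\epsilon\,\varrho^j\,1_{Z'}.
\end{align}
Together with \eqref{eq:varrho} and \eqref{eq:periodic}, this yields
\begin{align}\label{eq:nonlin}
\avg{|h|\,|\partial^2h|+|\partial h|^2}\leq P\epsilon^2R^{-d}=P\epsilon\tau.
\end{align}

\emph{Step 3. Curvature before the pullback.} Assume $P\epsilon$ is small, so that \eqref{eq:quad} applies. The function $\phi_R$ is independent of $v$, and $\psi$ is independent of $v$ and $x^1$. Hence the bracket in \eqref{eq:lin} vanishes for the pairs $(\phi_R,S_1)$ and $(\psi,S_2)$. By \eqref{eq:tube1} and \eqref{eq:psi},
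\begin{align*}
\Ric'(h_1)&=\varsigma\,\big[\epsilon\chi\rho-\tau\omega\big]\,\check S_1+E_1,\\
\Ric'(h_2)&=\varsigma\,\epsilon\chi\rho\,(\mu-1)\,\check S_2+E_2.
\end{align*}
Here $E_1$ collects the terms in which a derivative falls on $\chi$, and $E_2$ those in which a derivative falls on $\chi\rho$. We have $\avg{|E_1|}\leq P\tau/\ell$ by \eqref{eq:tube2}. Moreover, $|E_2|\leq P\epsilon\lambda^{-1}\varrho\,1_{Z'}$, so $\avg{|E_2|}\leq P\tau/\lambda$ by \eqref{eq:varrho}. With \eqref{eq:quad} and \eqref{eq:nonlin}, we obtain
\begin{align}\label{eq:three}
\varsigma\Ric(\eta+h)=-\tau\omega\,\check S_1+\epsilon\chi\rho\,\big[\check S_1-\check S_2\big]+\epsilon\chi\rho\mu\,\check S_2+E,
\end{align}
where
\begin{align}\label{eq:E}
\avg{|\Phi^*E|}\leq P\tau\,\big[\ell^{-1}+\lambda^{-1}+\epsilon\big].
\end{align}

\emph{Step 4. The cancellation.} We pull back the three main terms of \eqref{eq:three}. By \eqref{eq:pull}, $\Phi^*\theta=\rmd u+O(s^{-4})$. Also, $\tr_\eta S_1=-s^{-6}$, $\tr_\eta S_2=O(s^{-2})$, and $\Phi^*\eta$ is bounded. It follows that
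\begin{align}
\Phi^*\check S_1&=\rmd u^2+O(s^{-4}),\label{eq:c1}\\
\big|\Phi^*[\check S_1-\check S_2]\big|&\leq Cs^{-2}(1+\sigma^2),\label{eq:c2}\\
\Phi^*\check S_2&=(1-\sigma^2/s^2)\,\rmd u^2+O(1/s).\label{eq:c3}
\end{align}
Since $\omega\circ\Phi=\omega$ outside $Z'$, \eqref{eq:c1} gives
\begin{align*}
\avg{|\Phi^*(\tau\omega\check S_1)-\tau\omega\,\rmd u^2|}\leq C\tau\,\big[s^{-4}+R^{-d}\big].
\end{align*}
Since $|\sigma|\leq C\log\varrho$, \eqref{eq:c2}, \eqref{eq:varrho}, and \eqref{eq:periodic} give
\begin{align*}
\avg{|\Phi^*(\epsilon\chi\rho\,[\check S_1-\check S_2])|}\leq C\tau s^{-2}.
\end{align*}
For the third term, note that $\mu\circ\Phi=\mu$, because $\Phi$ preserves $y$ and $z$. At a point where $(\chi\rho)\circ\Phi$ and $\mu$ are both nonzero, we have $\zeta=1$ and $r\leq K^{-N}/2$, hence $\sigma=\sigma_N(\lambda x^1)$. Thus \eqref{eq:c3}, \eqref{eq:periodic}, and Lemma~\ref{lem:mart} give
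\begin{align*}
\avg{|\Phi^*(\epsilon\chi\rho\mu\,\check S_2)|}\leq C\tau\int_{[0,1]^2}\mu\;\int_0^1\Big[\Big|1-\frac{\sigma_N^2}{s^2}\Big|+\frac1s\Big]\leq\frac{C\tau}s.
\end{align*}

\emph{Step 5. Conclusion.} Set $\epsilon^{-1}=\lambda=\ell=s^C$, with an exponent so large that the right-hand side of \eqref{eq:E} is at most $\tau/s$, and that $s^4|h|\leq1/s$ by \eqref{eq:hbounds}. Let $R\geq s$. Then (i) follows from Step 1, (ii) from \eqref{eq:hbounds} and $\varrho\leq K^N$, and (iii) from \eqref{eq:PhiH2} and \eqref{eq:nonlin}. Steps 3 and 4 prove the first half of (iv).

For the second half, $\Scal(\eta+h)\circ\Phi$ is the trace of $\Phi^*\Ric(\eta+h)$ with respect to $\Phi^*(\eta+h)$. The trace of $\rmd u^2$ with respect to this metric is $O(1/s)$, by (i) and $\eta^{uu}=s^{-6}$.
\end{proof}

\subsection{The scalar block}
Now let $\eta:=-\rmd v^2+|\rmd\xi|^2$, and let norms and derivatives refer to the coordinates $(\xi^0,\xi):=(v,\xi)$.

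\begin{proposition}[Scalar block]\label{prop:scalar}
Let $s\geq C$, $\epsilon:=s^{-2}$, and $\ell:=s$. For both signs $\varsigma$ and all $R\geq10$, there is a smooth symmetric tensor $h$, supported in the interior of $Z$, which satisfies \textnormal{(i)--(iii)} from Proposition~\ref{prop:null} with $\Phi$ the identity, as well as
\begin{align}\label{eq:scalarblock}
\avg{|\Scal(\eta+h)+\varsigma\tau\omega|}\leq C\tau/s,\qquad\avg{|\Ric(\eta+h)|}\leq Cs^3\tau.
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1. Concentration.} Let $S:=\rmd v^2$, so that $\tr_\eta\check S=2/(d-1)$. Set $h_1:=-(d-1)\varsigma\epsilon\,\chi\phi_R\,\check S$ and $\gamma_1:=\eta+h_1$. By \eqref{eq:quad}, \eqref{eq:lin}, \eqref{eq:tube1}, and \eqref{eq:tube2},
\begin{align}\label{eq:s1}
\avg{|\Scal(\gamma_1)-\varsigma\,[\epsilon\chi\rho-\tau\omega]|}\leq C\tau\,\big[\ell^{-1}+\epsilon\big],\qquad\avg{|\Ric(\gamma_1)|}\leq C\tau.
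\end{align}
The metric $\gamma_1$ is diagonal, and its spatial entries are equal to one another.

\emph{Step 2. A circularly polarized wave.} Choose $\iota\in\{0,3\}$ with $\eta^{\iota\iota}=\varsigma$, and set
\begin{align*}
e(t):=\cos t\,\big[(\rmd\xi^1)^2-(\rmd\xi^2)^2\big]+2\sin t\;\rmd\xi^1\rmd\xi^2.
\end{align*}
Let $Q(k):=\mathrm D\calA(\eta)[k]\,\partial^2k+\calB(\eta)(\partial k,\partial k)$ be the quadratic part of $\Scal(\eta+k)$. We claim
\begin{align}\label{eq:Q}
Q\big(e(\lambda\xi^\iota)\big)=-\tfrac12\,\varsigma\lambda^2\qquad\text{for all }\lambda\in\R.
\end{align}
Indeed, for a small constant $a$, the metric $\eta+a\,e(\lambda\xi^\iota)$ has the form $\varsigma\,(\rmd\xi^\iota)^2+\gamma(\xi^\iota)$. With $H:=\frac12\gamma^{-1}\gamma'$, the scalar curvature of such a metric is
\begin{align*}
-\varsigma\,\big[2\,(\tr H)'+(\tr H)^2+\tr H^2\big].
\end{align*}
Here $\det\gamma$ is constant, so $\tr H=0$, and $\tr H^2=\frac12a^2\lambda^2+O(a^3)$. This proves \eqref{eq:Q}.

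\emph{Step 3. Conclusion.} Let $b:=\chi_0(v/(\ell R))\,\rho_0(\xi)$, so that $b^2=\chi\rho$. Set
\begin{align*}
h_2:=\sqrt2\,s^{-3}\,b\;e(s^2\xi^\iota),\qquad h:=h_1+h_2.
\end{align*}
The tensor $h_2$ is supported in $Z'$. For $j\leq2$, we have $|\partial^jh_2|\leq Cs^{2j-3}$ and $|\partial^jh_1|\leq Cs^{-2}$. With \eqref{eq:tube2}, this gives (i)--(iii). It also gives $|\Ric(\eta+h)|\leq Cs$ on $Z'$, which with \eqref{eq:s1} implies the second bound in \eqref{eq:scalarblock}.

For the scalar curvature, \eqref{eq:struct} and the same bounds yield on $Z'$
\begin{align*}
\Scal(\eta+h)=\Scal(\gamma_1)+\calA(\gamma_1)\,\partial^2h_2+Q(h_2)+O(s^{-3}).
\end{align*}
By the form of $\gamma_1$, we have $\gamma_1^{\iota\mu}e_{\mu\nu}=0$ and $\gamma_1^{\mu\nu}e_{\mu\nu}=0$, and likewise for $e'$ and $e''$. By the formula for $\calA$ after \eqref{eq:struct}, every term of $\calA(\gamma_1)\,\partial^2h_2$ in which a derivative falls on $e$ therefore vanishes. The remaining term is $O(s^{-3})$. Finally, by \eqref{eq:Q},
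\begin{align*}
Q(h_2)=-\varsigma s^{-2}b^2+O(s^{-4})=-\varsigma\epsilon\chi\rho+O(s^{-4}).
\end{align*}
Since $s^{-3}\avg{1_{Z'}}\leq C\tau/s$, the first bound in \eqref{eq:scalarblock} follows from \eqref{eq:s1}.
\end{proof}

\section{Existence of weak solutions}\label{sec:exist}

In this section, we prove Proposition~\ref{prop:local} and Theorem~\ref{thm:dense}. Fix a compact set $\calK$ of Lorentzian matrices. The constants $c$ and $C$ may now depend on $\calK$. Given $m\geq1$, we measure the failure of a smooth metric to be vacuum by
\begin{align*}
e_m(g):=|\Ric(g)|+m^4\,|\Scal(g)|.
\end{align*}
The weight compensates for the Ricci curvature that the scalar block produces.

\begin{lemma}[Extraction of a null component]\label{lem:atom}
There is $c>0$ with the following property. If $\gamma\in\calK$ and a symmetric tensor $T\neq0$ satisfies $|\tr_\gamma T|\leq c\,|T|$, then there are a $\gamma$-null covector $\nu$ with $|\nu|=1$ and a number $a$ with $0<|a|\leq|T|$ such that
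\begin{align*}
|T-a\,\nu^2|\leq(1-c)\,|T|.
\end{align*}
\end{lemma}

\begin{proof}
A quadratic form on covectors that vanishes on the null cone is a multiple of $\gamma^{-1}$. Hence the squares of null covectors span the trace-free symmetric tensors. So if $T\neq0$ is trace-free, the Euclidean product $T\cdot\nu^2$ is nonzero for some unit null covector $\nu$. The maximum of $|T\cdot\nu^2|$ over such $\nu$ is continuous in $(\gamma,T)$. By compactness, it is at least $c\,|T|$ whenever $|\tr_\gamma T|\leq c\,|T|$, for some $c>0$. Take a maximizer $\nu$ and $a:=T\cdot\nu^2$. Then $|T-a\nu^2|^2=|T|^2-a^2$.
\end{proof}

\begin{lemma}[Improvement near a point]\label{lem:point}
There are $c\in(0,1)$ and $C\geq1$ with the following property. Let $m\geq C$, and let $g$ be a smooth metric near $x_0\in\R^{1+d}$ with $g(x_0)\in\calK$ and $\Ric(g)(x_0)\neq0$. Then there is a compact convex neighborhood $W$ of $0$ such that for all sufficiently small $t>0$, there is a smooth Lorentzian metric $\tilde g$, equal to $g$ outside a compact subset of the interior of $W_t:=x_0+tW$, with $|\tilde g-g|\leq C/m$ and
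\begin{align*}
\int_{W_t}|\partial(\tilde g-g)|^2\leq m^C\int_{W_t}e_m(g),\qquad\int_{W_t}e_m(\tilde g)\leq(1-c)\int_{W_t}e_m(g).
\end{align*}
\end{lemma}

\begin{proof}
Abbreviate $T:=\Ric(g)(x_0)$, $\kappa:=\Scal(g)(x_0)$, and $e:=|T|+m^4|\kappa|$.

\emph{Step 1. Choice of the block.} We distinguish two cases.

In case A, $m^4|\kappa|\leq|T|$. Let $\nu$ and $a$ be given by Lemma~\ref{lem:atom} and set $s:=m^5$. Complete $\nu$ to a constant coframe in which $g(x_0)=-2\,\nu\,\rmd v+|\rmd x|^2+\rmd y^2$, and set $\rmd u:=\nu-\frac12s^{-6}\,\rmd v$. In the resulting linear coordinates centered at $x_0$, the metric $g(x_0)$ is \eqref{eq:eta}, and $\rmd u^2=\nu^2+O(s^{-6})$. We use Proposition~\ref{prop:null}.

In case B, $m^4|\kappa|>|T|$. Set $a:=\kappa$ and $s:=m$. Choose linear coordinates centered at $x_0$ in which $g(x_0)$ is the standard Minkowski metric. We use Proposition~\ref{prop:scalar}.

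In both cases, we let $\varsigma$ be the sign of $a$. The change of coordinates and its inverse can be taken bounded in terms of $\calK$. Hence the norms in the old and the new coordinates agree up to a factor $C$, and mean values are unchanged.

\emph{Step 2. Insertion.} Let $D:=(\tau/|a|)^{1/2}$. Then $D^2$ is a fixed multiple of $R^{-d}$, and $DR$ is a fixed multiple of $R^{1-d/2}$. As $R\to\infty$, the sets $DZ$ therefore run through all small homothetic copies $W_t$ of a fixed cylinder. On $Z$, define the matrix-valued functions
\begin{align*}
g_R(p):=g(Dp),\qquad\tilde g_R:=\Phi^*(g_R+h),
\end{align*}
and set $\tilde g(Dp):=\tilde g_R(p)$. Near $\partial Z$ we have $\tilde g_R=g_R$, so $\tilde g$ extends by $g$.

In the rest of the proof, $O(\cdot)$ and $o(\cdot)$ refer to $R\to\infty$ with $g$, $x_0$, and $m$ fixed. On $Z$,
\begin{align}\label{eq:gR}
|g_R-\eta|=O(DR),\qquad|\partial g_R|=O(D),\qquad|\partial^2g_R|=O(D^2).
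\end{align}
By (i) of Proposition~\ref{prop:null}, $|\tilde g_R-g_R|\leq C/s+o(1)$, which gives the $C^0$-bound.

Outside $Z'$, we have $\partial(\tilde g_R-g_R)=\partial h$. On $Z'$, the chain rule bounds this derivative by $Cs^6\big[|\partial^2\Phi|+|\partial h|\circ\Phi\big]+O(D)$. Since $\avg{1_{Z'}}=o(1)$, (i) and (iii) imply
\begin{align*}
\avg{|\partial(\tilde g_R-g_R)|^2}\leq s^C\tau+o(D^2).
\end{align*}
After undoing the scaling, the mean of $|\partial(\tilde g-g)|^2$ over $W_t$ is at most $s^C|a|+o(1)$. As $|a|\leq e$, and as the mean of $e_m(g)$ over $W_t$ tends to $e>0$, the first integral estimate follows.

\emph{Step 3. Curvature.} Let $\calF\in\{\Ric,\Scal\}$. By \eqref{eq:super}, \eqref{eq:gR}, and (ii),
\begin{align*}
\avg{|\calF(g_R+h)-\calF(g_R)-\calF(\eta+h)|}=O\big(R^{-d}\,[DR\log R+D^2R^2]\big)=o(D^2).
\end{align*}
By (i), this persists after pulling back by $\Phi$. Next, $\calF(g_R)=D^2\calF(g)(x_0)+o(D^2)$ uniformly on $Z$. Since $\Phi$ is the identity outside $Z'$ and $\rmd\Phi=O(1)$, the same holds in the mean for $\Phi^*\calF(g_R)$. Finally, curvature commutes with pullbacks, and $\calF(\tilde g)(Dp)=D^{-2}\calF(\tilde g_R)(p)$. Regarding $\calF(\tilde g)$ as a function of $p\in Z$, we conclude
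\begin{align}\label{eq:transplant}
\avg{|\calF(\tilde g)-\calF(g)(x_0)-D^{-2}\,\Phi^*\calF(\eta+h)|}=o(1).
\end{align}

\emph{Step 4. The gain.} Recall that $\varsigma D^{-2}\tau=a$. In case A, \eqref{eq:transplant} and (iv) give
\begin{align*}
\avg{|\Ric(\tilde g)-(T-\omega a\,\nu^2)|}+\avg{|\Scal(\tilde g)-\kappa|}\leq C\,|T|\,m^{-5}+o(1).
\end{align*}
By Lemma~\ref{lem:atom} and convexity, $|T-\omega a\nu^2|\leq(1-c\,\omega)\,|T|$ in the original coordinates. Hence
\begin{align*}
\avg{e_m(\tilde g)}\leq e-\big[c\,\avg{\omega}-C/m\big]\,|T|+o(1),
\end{align*}
and $|T|\geq e/2$. In case B, \eqref{eq:transplant} and \eqref{eq:scalarblock} give
\begin{align*}
\avg{|\Scal(\tilde g)-(1-\omega)\kappa|}\leq C\,|\kappa|/m+o(1),\qquad\avg{|\Ric(\tilde g)-T|}\leq Cm^3|\kappa|+o(1).
\end{align*}
Hence
\begin{align*}
\avg{e_m(\tilde g)}\leq e-\big[\avg{\omega}-C/m\big]\,m^4|\kappa|+o(1),
\end{align*}
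and $m^4|\kappa|\geq e/2$. Since $\avg{\omega}$ depends only on $d$, the second integral estimate follows in both cases for $m\geq C$ and large $R$.
\end{proof}

We use Vitali's covering theorem in the following form \cite[Ch.~IV, Thm.~3.1]{Saks}. Let $\mathcal V$ be a family of compact sets. Suppose every point of a set $U\subset\R^{1+d}$ lies in members of $\mathcal V$ of arbitrarily small diameter whose measure is at least a positive constant, depending on the point, times their diameter to the power $1+d$. Then countably many disjoint members of $\mathcal V$ cover $U$ up to a null set.

\begin{proposition}[Iteration step]\label{prop:step}
There are $c_1\in(0,1)$ and $C_1\geq1$, depending only on $\calK$, with the following property. Let $m\geq C_1$, let $\Omega\subset\R^{1+d}$ be open and bounded, and let $g$ be smooth near $\overline\Omega$ with values in $\calK$. Set $\calE_m(g):=\int_\Omega e_m(g)$. Then there is a Lorentzian metric $\tilde g\in g+C^\infty_{\mathrm c}(\Omega)$ with
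\begin{align*}
|\tilde g-g|\leq\frac{C_1}m,\qquad\|\partial(\tilde g-g)\|_{L^2(\Omega)}^2\leq m^{C_1}\,\calE_m(g),\qquad\calE_m(\tilde g)\leq(1-c_1)\,\calE_m(g).
\end{align*}
\end{proposition}

\begin{proof}
We may assume $\calE_m(g)>0$. Apply Vitali's theorem to the set $\Omega\cap\{\Ric(g)\neq0\}$ and to those sets $W_t$ from Lemma~\ref{lem:point} that lie in $\Omega$. We obtain finitely many disjoint such sets which carry at least half of $\calE_m(g)$. Modify $g$ on each of them by Lemma~\ref{lem:point}, and take $c_1:=c/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $\calK$ be a closed neighborhood of $\calK_0$, of some radius $\varepsilon_0\in(0,1)$, that consists of Lorentzian matrices. Let $\varepsilon\leq\varepsilon_0$. With $c_1$ and $C_1$ from Proposition~\ref{prop:step}, fix $q>1$ so close to $1$ that
\begin{align*}
\vartheta:=q^{C_1+4}\,(1-c_1)<1.
\end{align*}
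Set $m_0:=C_1q/((q-1)\,\varepsilon)$ and $m_k:=m_0q^k$. Then $m_k\geq C_1$ and $\sum_{k\geq0}C_1/m_k=\varepsilon$.

Define $g_{k+1}$ from $g_k$ by Proposition~\ref{prop:step} with $m=m_k$. Inductively, $|g_k-g_0|\leq\varepsilon$, so $g_k$ takes values in $\calK$ and the construction can be continued. The sequence converges uniformly. Since $\calE_{m_{k+1}}\leq q^4\,\calE_{m_k}$, we have
\begin{align*}
\calE_{m_k}(g_k)&\leq\big[q^4(1-c_1)\big]^k\,\calE_{m_0}(g_0),\\
\|\partial(g_{k+1}-g_k)\|_{L^2(\Omega)}^2&\leq m_0^{C_1}\,\vartheta^k\,\calE_{m_0}(g_0).
\end{align*}
The first line shows $\Ric(g_k)\to0$ in $L^1(\Omega)$. The second shows convergence in $H^1(\Omega)$. Summing it and using $\calE_{m_0}(g_0)\leq Cm_0^4\,\|\Ric(g_0)\|_{L^1(\Omega)}$ gives the claimed estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Cover $M$ by a locally finite sequence of coordinate balls $B_i$, each relatively compact in its chart. The open sets
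\begin{align*}
\Omega_i:=\Big[B_i\setminus\bigcup_{j<i}\overline B_j\Big]\cap\{\Ric(g_0)\neq0\}
\end{align*}
are disjoint, and they cover $\{\Ric(g_0)\neq0\}$ up to a null set. Apply Proposition~\ref{prop:local} on each $\Omega_i$, with a $C^0$-bound so small that it implies the bound by the function $\varepsilon$ there. Denote the resulting sequences by $(g_{i,k})_k$.

The metrics $g_k:=g_0+\sum_i(g_{i,k}-g_0)$ are smooth, as the sum is locally finite. They converge locally uniformly and in $H^1_\loc$ to a Lorentzian metric $g$. Near each point outside $\bigcup_i\Omega_i$ we have $g_k=g_0$. Hence $g=g_0$ on that set, and $\Ric(g_k)$ vanishes almost everywhere on it. It follows that $\Ric(g_k)\to0$ in $L^1_\loc(M)$, and Lemma~\ref{lem:closed} applies.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Proof of Theorem~\ref{thm:nonuniq}}
For a time-oriented continuous metric, let $l_+(x,y)$ be the supremum of the lengths of future-directed Lipschitz causal curves from $x$ to $y$, and $0$ if there are none.

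\begin{definition}[Isometric embedding]\label{def:emb}
A continuous injective map $\Psi$ between strongly causal spacetimes of the same dimension with continuous metrics is an \textbf{isometric embedding} if every point has a neighborhood $V$ such that $l_+'(\Psi(x),\Psi(y))=l_+(x,y)$ for all $x,y\in V$.
\end{definition}

Such a map is open by invariance of domain. By strong causality, the time separation of nearby points is determined by the metric near them. Hence the definition includes all $C^1$-embeddings that preserve the metric and the time orientation.

We use the theorem of Hawking--King--McCarthy \cite{HKM}, cf.~\cite[Thm.~4.17]{BEE}: a bijection between smooth strongly causal spacetimes that preserves the time separation is a smooth isometry. We also use that every smooth spacelike Cauchy hypersurface of a smooth globally hyperbolic spacetime is a level set of a smooth Cauchy temporal function, cf.~Bernal--S\'anchez \cite{BS}.

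\begin{lemma}[Mass is a local invariant]\label{lem:mass}
Suppose a homeomorphism between nonempty open subsets of the Schwarzschild exteriors of masses $\sfm>0$ and $\sfm'>0$ preserves the time separation. Then $\sfm=\sfm'$.
\end{lemma}

\begin{proof}
By strong causality, the homeomorphism maps a sufficiently small chronological diamond onto a chronological diamond. Diamonds are causally convex, so their intrinsic time separation is the ambient one. By the theorem of Hawking--King--McCarthy, the restriction is a smooth isometry.

In the Schwarzschild metric with $g_{tt}=-(1-2\sfm\,r^{2-d})$, the Kretschmann scalar is $c_d\,\sfm^2r^{-2d}$, where $c_d>0$. Thus the function $\hat r:=\sfm^{-1/d}\,r$ is preserved by isometries. So is $g^{-1}(\rmd\hat r,\rmd\hat r)+2\,\hat r^{2-d}=\sfm^{-2/d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonuniq}]
\emph{Step 1. Construction.} Choose normal coordinates for $\bar g$ around a point of $B$. Let $\gamma_\sfm$ be the Schwarzschild metric of mass $\sfm$, written in normal coordinates around a point of its exterior, with matching time orientation. Then $\gamma_\sfm-\bar g$ vanishes to second order at the origin. Let $\zeta$ be a cutoff function supported in the open unit ball and equal to $1$ near the closed ball of radius $1/2$. For small $\delta>0$, set
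\begin{align*}
g_0:=\bar g+\zeta(\cdot/\delta)\,(\gamma_\sfm-\bar g).
\end{align*}
As $\delta\to0$, we have $g_0\to\bar g$ in $C^1$, while the second derivatives of $g_0$ stay bounded. Moreover, $\Ric(g_0)$ vanishes outside $\Omega:=\{\delta/2<|x|<\delta\}$. Hence $\|\Ric(g_0)\|_{L^1}=O(\delta^{1+d})$.

Apply Proposition~\ref{prop:local} on $\Omega$, with $\calK_0$ a fixed neighborhood of the Minkowski matrix and a small $C^0$-bound $\varepsilon'$. Extend the limit by $g_0$ and call it $g_\sfm$. By Lemma~\ref{lem:closed}, it is a weak solution on $M$. Choosing first $\varepsilon'$ and then $\delta$ small gives (i). Since $g_\sfm=\gamma_\sfm$ on $\{|x|<\delta/2\}$, we also have (iii).

\emph{Step 2. Global hyperbolicity.} Let $t\colon M\to\R$ be a smooth Cauchy temporal function for $\bar g$ with level set $\Sigma$. By making the perturbation smaller, we may assume $\rmd t$ is timelike for $g_\sfm$. Let $A$ be the support of $g_\sfm-\bar g$ and let $A'$ be a compact neighborhood of $A$. On $A'$, we have $\rmd t(w)\geq c\,|w|$ for all future-directed $g_\sfm$-causal vectors $w$.

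Suppose $t$ is bounded above along a future inextendible $g_\sfm$-causal curve. Then, from any initial parameter on, the part of the curve in $A'$ has finite Riemannian length. So the curve eventually stays in $A'$ or eventually avoids $A$. In the first case, it has an endpoint. In the second, it is eventually $\bar g$-causal, and $t$ is unbounded along it. Both are contradictions. The same argument applies towards the past, which proves (ii). In particular, $g_\sfm$ is strongly causal.

\emph{Step 3. Embeddings.} Let $(M',g')$ be a strongly causal spacetime with continuous metric. If $(M,g_\sfm)$ embeds isometrically into it, then by (iii) and strong causality there is a nonempty open set $V_\sfm\subset M'$ that is homeomorphic to an open subset of the Schwarzschild exterior of mass $\sfm$, by a map preserving the time separation. By Lemma~\ref{lem:mass}, the sets $V_\sfm$ for distinct masses are disjoint. Since $M'$ is second countable, there are at most countably many of them. This proves (iv).
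\end{proof}

\subsection{Proof of Corollary~\ref{cor:connect}}
\begin{proof}[Proof of Corollary~\ref{cor:connect}]
By Choquet-Bruhat \cite{CB52}, smooth solutions of the constraint equations have smooth vacuum developments. Since $\Sigma$ is compact, Gaussian coordinates express these as $-\rmd t^2+\gamma_{i,t}$ on $(i-\delta,i+\delta)\times\Sigma$, for $i\in\{0,1\}$ and some $\delta\in(0,1/2)$. Let $I:=(-\delta,1+\delta)$. By a partition of unity in $t$, there is a smooth family $(\gamma_t)_{t\in I}$ of Riemannian metrics on $\Sigma$ with $\gamma_t=\gamma_{i,t}$ for $|t-i|\leq\delta/2$.

Apply Theorem~\ref{thm:dense} to $g_0:=-\rmd t^2+\gamma_t$, with $\varepsilon$ so small that $\rmd t$ remains timelike. The resulting weak solution equals $g_0$ near both slices $\{i\}\times\Sigma$. On every compact slab $[a,b]\times\Sigma$, the increase of $t$ along a causal curve controls its Riemannian length. Hence no inextendible causal curve has an end inside such a slab, and all slices are Cauchy hypersurfaces.
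\end{proof}

\begin{thebibliography}{99}

\bibitem{BI} C.~Barrab\`es and W.~Israel, \emph{Thin shells in general relativity and cosmology: the lightlike limit}, Phys. Rev. D \textbf{43} (1991), 1129--1142.

\bibitem{BEE} J.~K.~Beem, P.~E.~Ehrlich, and K.~L.~Easley, \emph{Global Lorentzian geometry}, 2nd ed., Marcel Dekker, New York, 1996.

\bibitem{BS} A.~N.~Bernal and M.~S\'anchez, \emph{Further results on the smoothability of Cauchy hypersurfaces and Cauchy time functions}, Lett. Math. Phys. \textbf{77} (2006), 183--197.

\bibitem{Braun} M.~Braun, \emph{$p$-Harmonic gauge and the regularity of spacetime isometries}, preprint, arXiv:2611.29643.

\bibitem{BV} T.~Buckmaster and V.~Vicol, \emph{Nonuniqueness of weak solutions to the Navier--Stokes equation}, Ann. of Math. (2) \textbf{189} (2019), 101--144.

\bibitem{Bur} G.~A.~Burnett, \emph{The high-frequency limit in general relativity}, J. Math. Phys. \textbf{30} (1989), 90--96.

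\bibitem{CH} E.~Calabi and P.~Hartman, \emph{On the smoothness of isometries}, Duke Math. J. \textbf{37} (1970), 741--750.

\bibitem{CS} P.~Cameron and J.~Sbierski, \emph{Spherically symmetric inextendibility of weak null singularities with Christoffel symbols in $L^s_{\mathrm{loc}}$}, preprint, arXiv:2609.05167.

\bibitem{CB52} Y.~Choquet-Bruhat, \emph{Th\'eor\`eme d'existence pour certains syst\`emes d'\'equations aux d\'eriv\'ees partielles non lin\'eaires}, Acta Math. \textbf{88} (1952), 141--225.

\bibitem{CB69} Y.~Choquet-Bruhat, \emph{Construction de solutions radiatives approch\'ees des \'equations d'Einstein}, Comm. Math. Phys. \textbf{12} (1969), 16--35.

\bibitem{CBG} Y.~Choquet-Bruhat and R.~Geroch, \emph{Global aspects of the Cauchy problem in general relativity}, Comm. Math. Phys. \textbf{14} (1969), 329--335.

\bibitem{Chd} D.~Christodoulou, \emph{The formation of black holes in general relativity}, European Mathematical Society, Z\"urich, 2009.

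\bibitem{Chr} P.~T.~Chru\'sciel, \emph{On maximal globally hyperbolic vacuum space-times}, arXiv:1112.5779.

\bibitem{DLS} C.~De Lellis and L.~Sz\'ekelyhidi, Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. (2) \textbf{170} (2009), 1417--1436.

\bibitem{ES} A.~Einstein and E.~G.~Straus, \emph{The influence of the expansion of space on the gravitation fields surrounding the individual stars}, Rev. Modern Phys. \textbf{17} (1945), 120--124.

\bibitem{GT} R.~Geroch and J.~Traschen, \emph{Strings and other distributional sources in general relativity}, Phys. Rev. D \textbf{36} (1987), 1017--1031.

\bibitem{GW} S.~R.~Green and R.~M.~Wald, \emph{New framework for analyzing the effects of small scale inhomogeneities in cosmology}, Phys. Rev. D \textbf{83} (2011), 084020.

\bibitem{HKM} S.~W.~Hawking, A.~R.~King, and P.~J.~McCarthy, \emph{A new topology for curved space-time which incorporates the causal, differential, and conformal structures}, J. Math. Phys. \textbf{17} (1976), 174--181.

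\bibitem{HL} C.~Huneau and J.~Luk, \emph{High-frequency solutions to the Einstein equations}, Classical Quantum Gravity \textbf{41} (2024), 143002.

\bibitem{John} F.~John, \emph{Rotation and strain}, Comm. Pure Appl. Math. \textbf{14} (1961), 391--413.

\bibitem{Kah} J.-P.~Kahane, \emph{Trois notes sur les ensembles parfaits lin\'eaires}, Enseign. Math. (2) \textbf{15} (1969), 185--192.

\bibitem{LL} B.~Le Floch and P.~G.~LeFloch, \emph{Stability and instability of torus-symmetric Einstein spacetimes with square-integrable connection}, preprint, arXiv:2605.31585.

\bibitem{LM} P.~G.~LeFloch and C.~Mardare, \emph{Definition and stability of Lorentzian manifolds with distributional curvature}, Port. Math. \textbf{64} (2007), 535--573.

\bibitem{LS} P.~G.~LeFloch and J.~Smulevici, \emph{Weakly regular $T^2$-symmetric spacetimes. The global geometry of future Cauchy developments}, J. Eur. Math. Soc. \textbf{17} (2015), 1229--1292.

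\bibitem{Loh} J.~Lohkamp, \emph{Curvature $h$-principles}, Ann. of Math. (2) \textbf{142} (1995), 457--498.

\bibitem{LR} J.~Luk and I.~Rodnianski, \emph{Local propagation of impulsive gravitational waves}, Comm. Pure Appl. Math. \textbf{68} (2015), 511--624.

\bibitem{MS} S.~Modena and L.~Sz\'ekelyhidi, Jr., \emph{Non-uniqueness for the transport equation with Sobolev vector fields}, Ann. PDE \textbf{4} (2018), Paper No.~18.

\bibitem{Nash} J.~Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. (2) \textbf{60} (1954), 383--396.

\bibitem{OAI} OpenAI, \emph{Generic future inextendibility with square-integrable connection near a fixed Kerr spacetime}, preprint, 2026, github.com/openai/math.

\bibitem{Par} D.~Parlongue, \emph{Geometric uniqueness for non-vacuum Einstein equations and applications}, preprint, arXiv:1109.0644.

\bibitem{Saks} S.~Saks, \emph{Theory of the integral}, 2nd ed., Monografie Matematyczne, vol.~7, Warsaw, 1937.

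\bibitem{Sch} V.~Scheffer, \emph{An inviscid flow with compact support in space-time}, J. Geom. Anal. \textbf{3} (1993), 343--401.

\bibitem{Shn} A.~Shnirelman, \emph{On the nonuniqueness of weak solution of the Euler equation}, Comm. Pure Appl. Math. \textbf{50} (1997), 1261--1286.

\end{thebibliography}

\end{document}
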